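\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\barqp}{\overline{\mathbb Q}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
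\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Rcr}{R^{\mathrm{cr}}}

\title{Torsion primes in the $K$-theory of totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be any totally real or CM number field. We show that the logarithm of a prime dividing the order of $K_{2n}(\cO_F)$ is bounded by a polynomial in $n$ and the discriminant. The proof shows that, away from explicit primes, this order divides an integer measuring congruences between cusp forms and an Eisenstein series on $\GL_3$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper bounds the primes that occur in the even $K$-groups of rings of integers, using congruences between automorphic forms. Let $F$ be a number field, and let $D_F$ be the absolute value of its discriminant. The groups $K_{2n}(\cO_F)$, $n\geq 1$, are finite by theorems of Quillen and Borel. If $F$ is totally real and $n$ is odd, their orders are expressed in terms of $\zeta_F(-n)$ by the main conjecture \cite{Wil90}. In all other cases $\zeta_F(-n)=0$. Lichtenbaum's formula then contains a regulator, and it bounds the order only as well as one can bound the regulator from below. Unless regulators are extremely small, the logarithm of the order should grow at most polynomially in $n$.

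The first upper bounds were obtained by Soul\'e, for $\Z$ in connection with Vandiver's conjecture \cite{Sou99}, and then for general $F$ \cite{Sou03}. They were improved by Bayer-Fluckiger, Emery and Houriet \cite{BEH}. These arguments use the homology of $\GL_N(\cO_F)$ with $N$ growing with $n$. The resulting bound for the \emph{logarithm} of a torsion prime is more than exponential in $n$, and involves a power of $D_F$ whose exponent grows with $n$. We obtain a polynomial bound for all totally real and CM fields:

\begin{theorem}[Theorem \ref{thm_bound}]\label{intro_bound}
Let $F$ be a totally real or CM field, and let $d$ be the degree of its maximal totally real subfield. If $n\geq 2$ and $p$ is a prime dividing $\#K_{2n}(\cO_F)$, then
\[ \log p\leq c(d)\,D_F^{8}\,n^{3d+1}, \]
where $c(d)$ depends only on $d$.
\end{theorem}

The field $F$ need not be abelian, or even soluble, over $\Q$, so no Euler system is available. Theorem \ref{intro_bound} comes from a divisibility. For a CM field $L$, let $\cA_n(L)$ be the finite set of conjugate self-dual cuspidal automorphic representations $\Pi$ of $\GL_3(\mathbb A_L)$ which are unramified at all finite places and have parameter $(z/\bar z)^n\oplus 1\oplus(z/\bar z)^{-n}$ at all infinite places. If $w$ is a finite place of $L$ of norm $q_w$, let $a_w(\Pi)$ be the trace of the Satake parameter of $\Pi_w$, and set
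\[ N_{n,w}=\prod_{\Pi\in\cA_n(L)}q_w^n\bigl(q_w^n+1+q_w^{-n}-a_w(\Pi)\bigr). \]
This is a non-zero integer.

\begin{theorem}[Theorem \ref{thm_main}]\label{intro_main}
Let $L$ be a CM field with class number $h_L$, let $\delta$ be the quadratic character of $L$ over its maximal totally real subfield, and let $n\geq2$. Let $p$ be a prime satisfying the following conditions.
\begin{enumerate}
\item $p>4n+2$, and $p\nmid q_wD_Lh_L$.
\item $p$ does not divide the numerator of $L(-2n,\delta)$.
\end{enumerate}
Then the $p$-part of $\#K_{2n}(\cO_L)$ divides $N_{n,w}$.
\end{theorem}

The excluded primes are small enough to satisfy Theorem \ref{intro_bound}, but we do not bound the powers to which they occur. Nor do we reach the much stronger dependence on $D_F$ conjectured in \cite{Sou03}.

\paragraph*{Methods.} Ribet's method \cite{Rib76}, which was applied to $U(3)$ in \cite{BC04}, turns a congruence into a Galois cohomology class. We go in the other direction. The group $K_{2n}(\cO_L)\otimes\Z_p$ is dual to a Selmer group for $\Q_p/\Z_p(-n)$, and so describes the lower triangular deformations of $\epsilon^n\oplus1\oplus\epsilon^{-n}$ which are ordinary and conjugate self-dual. A count of equations shows that these cannot be isolated from the irreducible deformations. It then remains to prove that the irreducible deformations are automorphic.

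The lifting theorems of \cite{Tho15,ANT20} do not apply, because the residual constituents are not all conjugate self-dual and become trivial over $L(\zeta_p)$. We follow the strategy of Skinner and Wiles \cite{SW99}: we patch at irreducible one-dimensional points, and pass between components by a connectedness theorem. The patching uses the techniques of Pan \cite{Pan22} and Newton--Thorne \cite{NT23}.

This strategy needs an extension of the base field in which certain class groups have rank small compared with the degree. Skinner and Wiles find one using a theorem of Washington, which confines them to abelian fields. (Dotto and Thorne \cite{DT26} have recently avoided this restriction in rank 2, by a different method.) We construct such an extension of an arbitrary base as a tower of cyclic extensions of degree $p$. Each is ramified at one auxiliary prime, chosen so that a Massey product pairing is non-degenerate. The degree is then multiplied by $p$, while the ranks increase by at most $p$. For the general principle that Massey products govern such growth, see \cite{LLSWW}.

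\paragraph*{Structure of this paper.} Notation is fixed in \S\ref{sec_notation}. In \S\ref{sec_algebra} we prove the result in commutative algebra which produces the divisibility. In \S\ref{sec_forms} we collect the facts that we need from Hida theory. In \S\ref{sec_galois} we study deformation rings and construct three kinds of auxiliary primes. The patching and connectedness arguments occupy \S\ref{sec_rt}, and Theorems \ref{intro_bound} and \ref{intro_main} are proved in \S\ref{sec_main}.

\section{Notation and normalizations}\label{sec_notation}

If $F$ is a CM field, $F^+$ denotes its maximal totally real subfield, and $d_F=[F^+:\Q]$. Until \S\ref{sec_application} we fix a CM field $L$, an integer $n\geq2$, a prime $p>4n+2$ unramified in $L$, and an isomorphism $\iota:\barqp\to\mathbb C$. Frobenius elements are geometric. We write $\epsilon$ for the $p$-adic cyclotomic character, and $\omega$ for both its reduction and the Teichm\"uller lift of that reduction. The character $\chi=\omega^n\delta^{n+1}$ of $G_{L^+}$ is totally odd. By the Greenberg--Wiles formula we mean the comparison of a Selmer group with its dual in \cite[8.7.9]{NSW}.

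\paragraph*{Automorphic representations.} For $\Pi\in\cA_n(F)$, let $r(\Pi):G_F\to\GL_3(\barqp)$ be the twist by $\epsilon$ of the representation of \cite[Theorem 2.1.1]{BGGT}. It is conjugate self-dual, unramified outside $p$, and crystalline with Hodge--Tate weights $n,0,-n$. For $w\nmid p$ we have $\iota\tr r(\Pi)(\Frob_w)=a_w(\Pi)$. We use freely that regular algebraic conjugate self-dual cuspidal representations are tempered and satisfy local-global compatibility at all finite places \cite{Car12,Car14}.

In particular $|a_w(\Pi)|\leq3$. Using the Galois representations for all primes, and weak admissibility at the prime below $w$, one sees that $q_w^na_w(\Pi)$ is an algebraic integer. The set $\cA_n(L)$ is stable under $\mathrm{Aut}(\mathbb C)$ \cite[Th\'eor\`eme 3.13]{Clo90}. Hence $N_{n,w}$ is an integer, and
\begin{equation}\label{eq_size}
0<|N_{n,w}|\leq(q_w^n+2)^{2\#\cA_n(L)}.
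\end{equation}

\paragraph*{Fields and Galois groups.} Choose a totally positive $m\in L^+$ such that $L^+_v[X]/(X^2-m)\cong L\otimes_{L^+} L_v^+$ for each finite place $v$ which divides $p$ or ramifies in $L$. Set $F_0=L(\sqrt{-3},\sqrt m)$. We call a CM field $F\supset F_0$ \emph{admissible} if $F^+/F_0^+$ is a tower of cyclic extensions of degree $p$, unramified above $p$. For such $F$, the prime $p$ is unramified, $F/F^+$ is unramified at all finite places, and the places above $p$ split in $F/F^+$.

Let $\Omega$ be the maximal pro-$p$ extension of $F_0(\zeta_p)$, and fix a complement $\Delta\cong\Z/2\times\F_p^\times$ to $\Gal(\Omega/F_0(\zeta_p))$ in $\Gal(\Omega/F_0^+)$. It fixes $F^+$ for every admissible $F$.

Let $F$ be admissible or equal to $L$, and let $Q$ be a finite set of places of $F^+$. Let $\Gamma_Q=\Gamma_{F,Q}$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $F(\zeta_p)$ unramified outside $p$ and $Q$. Then $\Gamma_Q=P_Q\rtimes\Delta$, where $P_Q$ is a finitely generated pro-$p$ group. We omit $Q$ when it is empty. A superscript $0$, as in $\Gamma^0$ and $\Delta^0$, denotes the kernel of $\delta$. We fix $c\in\Delta-\Delta^0$.

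For each place $v|p$ of $F^+$ we choose a decomposition group $G_v$ in which $G_v\cap\Delta$ is a complement to the Sylow $p$-subgroup. This is possible by the Schur--Zassenhaus theorem. For admissible $F$ we make this choice in $\Gal(\Omega/F^+)$; it singles out a place $\tilde v$ of $F$ above $v$.

\paragraph*{The residual representation.} Let $J$ be the antidiagonal matrix with entries $1,-1,1$, and let $\cG=\GL_3\rtimes\{1,\jmath\}$, where $\jmath g\jmath=J\,{}^tg^{-1}J^{-1}$. Define
\[ r_0:\Delta\to\cG(\Z_p),\qquad r_0(g)=\diag(\chi(g),1,\chi(g)^{-1})\,\jmath^{(1-\delta(g))/2}. \]
We also regard $r_0$ as a homomorphism on $\Gamma_Q$. Write $\mathfrak{gl}_3=\fb\oplus\fn_1\oplus\fn_2$, where $\fb$ consists of the upper triangular matrices, $\fn_1=\langle E_{21},E_{32}\rangle$ and $\fn_2=\langle E_{31}\rangle$. Let $\ft$ be the diagonal subalgebra. Under $r_0$ we have
\begin{equation}\label{eq_characters}
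\ft=1\oplus\delta\oplus\delta,\qquad \fn_1=\omega^{-n}\oplus\omega^{-n}\delta,\qquad\fn_2=\omega^{-2n}\delta,
\end{equation}
and the nilradical of $\fb$ is dual to $\fn_1\oplus\fn_2$. Each complex conjugation fixes a subspace of $\mathfrak{gl}_3$ of rank 3. Our assumptions on $p$ imply that the characters $\omega^i$, $-2n\leq i\leq2n+1$, are distinct on each inertia group above $p$.

\section{A result on graded complete intersections}\label{sec_algebra}

Let $S=\Z_p\llbracket z_1,\dots,z_h,x_1,\dots,x_k\rrbracket$, with $h\geq1$. Give each $z_i$ weight 1 and each $x_i$ a negative integer weight, and let $S_m$ be the closed span of the monomials of weight $m$. Then $S_0$ is a complete Noetherian local ring, and $Y=\Proj\bigoplus_{m\geq0}S_m$ is a closed subscheme of $\mathbb P^{h-1}_{S_0}$.

The locus $Y_0\subset Y$ where $x=0$ is $\mathbb P^{h-1}_{\Z_p}$, and it contains all closed points of $Y$. The completion of $Y$ along $Y_0$ is that of a vector bundle of rank $k$ along its zero section. Thus $Y$ is regular, of dimension $h+k$ at each closed point. On $Y-Y_0$ the ratios $z_i/z_j$ are locally ratios of elements of $S_0$, so $Y-Y_0\to\Spec S_0$ is quasi-finite.

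\begin{theorem}\label{thm_algebra}
Let $f_1,\dots,f_{h+k-1}\in S$ be homogeneous, with zero scheme $X\subset Y$. Suppose that:
\begin{enumerate}
\item $f_1,\dots,f_b$ have weight 1, and the other $f_j$ lie in the ideal $(x)$;
\item modulo $(x)$, the coefficients of the linear forms $f_1,\dots,f_b$ form a matrix $\mathbf M$ with entries in $p\Z_p$ which presents a finite $\Z_p$-module $H$;
\item every point of $X$ of characteristic $p$ lies in $Y_0$.
\end{enumerate}
Then $X[1/p]$ is finite over $\Q_p$. For each $\ell\in S_0\cap(x)$, the norm of $\ell$ from $X[1/p]$ to $\Q_p$ lies in $\#H\cdot\Z_p$.
\end{theorem}

\begin{proof}
The scheme $X$ contains $\mathbb P^{h-1}_{\F_p}$, so need not have the expected dimension. We therefore deform it. Let $B=\Z_p\llbracket t\rrbracket$, where $t=(t_{ji})$ is a $b\times h$ matrix of indeterminates. Form $Y_B$ from $B\llbracket z,x\rrbracket$ as above. Let $\cX\subset Y_B$ be defined by $f_j+\sum_it_{ji}z_i$ for $j\leq b$, and by $f_j$ for $j>b$.

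The image of $\cX$ in $\Spec B\llbracket z,x\rrbracket_0$ is closed. By (3), its fibre over the closed point of $B$ is a single point, so it is finite over $B$. Therefore $\cX$ is proper over $B$, and quasi-finite away from
\[ \cX_0=\{z\in\mathbb P_B^{h-1}\mid(\mathbf M+t)z=0\}. \]
Where $z_i\neq0$, these $b$ equations determine the $i$th column of $t$. Since $H$ is finite we have $b\geq h$, so $\dim\cX_0=\dim B+h-1-b<\dim B$.

Every component of $\cX$ has dimension at least $\dim B$, by counting equations. So no component lies in $\cX_0$, and each is generically finite and dominant over $B$. It follows that $\cX$ is a local complete intersection of dimension $\dim B$, and that $C=H^0(\cX,\cO_\cX)$ is a finite torsion-free $B$-algebra. As $B$ is normal, the characteristic polynomial of $\ell$ on $C\otimes\Frac B$ has coefficients in $B$. By the Cayley--Hamilton theorem, the norm $\nu\in B$ of $\ell$ lies in $\ell C$.

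Consequently $\nu$ vanishes on the image of $\cX_0$, which is the zero set of the ideal $I$ of $h\times h$ minors of $\mathbf M+t$. The entries of $\mathbf M+t$ are coordinates on $B$. Thus $B/I$ is a completion of a generic determinantal ring over $\Z_p$, which is an excellent domain \cite[Theorem 2.11]{BV88}. So $B/I$ is reduced, and $\nu\in I$. Setting $t=0$ gives $\nu(0)\in\#H\cdot\Z_p$.

Finally, the prime $(t)$ is not in the image of $\cX_0$, because $H$ is finite. Over $B_{(t)}$ the scheme $\cX$ is therefore finite. It is Cohen--Macaulay with dominant components, hence flat. Its closed fibre is $X[1/p]$, so $\nu(0)$ is the norm in the statement.
\end{proof}

\section{Ordinary forms on $U(3)$}\label{sec_forms}

Let $F$ be admissible. Let $\Lambda\cong\Z_p\llbracket X_1,\dots,X_{3d_F}\rrbracket$ be the universal deformation ring of the characters $\omega^{n(2-i)}$ of $\cO_{F_{\tilde v}}^\times$, for $v|p$ and $i=1,2,3$. We regard the universal characters $\psi_{v,i}$ as characters of inertia, by class field theory. Let $e_i\in\Z_p[\Delta^0]$ be the idempotent of $\omega^{n(2-i)}$.

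Let $\cP_Q$ be the universal complete Noetherian local $\Lambda$-algebra carrying a continuous 3-dimensional pseudocharacter $T$ of $\Gamma_Q^0$ which lifts $\tr r_0\bmod p$ and satisfies
\begin{align}
T(cgc^{-1})&=T(g^{-1})&&(g\in\Gamma_Q^0),\label{eq_dual}\\
T(e_ige_jh)&=0&&(i>j,\ g\in G_v,\ h\in\Gamma_Q^0),\label{eq_ord}\\
T(e_ig)&=\psi_{v,i}(g)&&(g\text{ in the inertia group at }\tilde v),\label{eq_weight}
\end{align}
for all $v|p$. It exists by \cite[\S3]{Che14}. By (\ref{eq_weight}), it is topologically generated over $\Z_p$ by the values of $T$.

Suppose that each $v\in Q$ splits in $F$ and has $q_v\equiv1\bmod p$. Choose a place $\tilde v$ above $v$, and let $C_Q$ be the maximal $p$-power quotient of $\prod_{v\in Q}(k(\tilde v)^\times)^3$. An element $\tau$ of the inertia group at $\tilde v$ gives three elements $\langle\tau\rangle_1,\langle\tau\rangle_2,\langle\tau\rangle_3$ of $C_Q$.

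Take the totally definite unitary group in three variables for $F/F^+$. Use hyperspecial level away from $p$ and $Q$. At $Q$, use the kernel of the map from the Iwahori subgroup to $C_Q$. Consider the Pontryagin dual of the space of ordinary forms with coefficients in $\Q_p/\Z_p$ and infinite level at $p$. Let $M_Q$ be its direct summand on which the residual Galois representation (twisted by $\epsilon$) is $\omega^n\oplus1\oplus\omega^{-n}$, with the ordinary characters at each $\tilde v|p$ in this order.

\begin{proposition}\label{prop_hida}
$M_Q$ is a $\cP_Q[C_Q]$-module with the following properties.
\begin{enumerate}
\item It is finite free over $\Lambda[C_Q]$.
\item If $v\in Q$ and $\tau$ lies in the inertia group at $\tilde v$, the characteristic polynomial of $\tau$ under $T$ acts as $\prod_j(X-\langle\tau\rangle_j)$.
\item The Iwahori--Hecke algebras at the places of $Q$ act $\cP_Q$-linearly on the coinvariants $(M_Q)_{C_Q}$, and the product of their spherical idempotents cuts out $M_\emptyset$. On these coinvariants, the characteristic polynomial of a Frobenius lift at $\tilde v$ acts as $\prod_j(X-\theta_{v,j})$, where the $\theta_{v,j}$ are the Bernstein generators.
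\item Let $y:\cP_\emptyset\to\barqp$ be a continuous homomorphism sending $\psi_{v,i}$ to $\epsilon^{n(2-i)}$ and $T$ to the trace of an irreducible representation $r$. Then $y$ is in the support of $M_\emptyset$ if and only if $r\cong r(\Pi)$ for some $\Pi\in\cA_n(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
This is Hida theory as developed in \cite[\S2]{Ger19}; see \cite[\S\S2, 4]{Tho15} for residually reducible maximal ideals. No auxiliary level is needed for (1), since $[F(\zeta_p):F]>3$ implies that $\GL_3(F)$ has no element of order $p$.

The unramified Hecke algebra is reduced and its classical points are dense. At each of them there is a conjugate self-dual Galois representation, ordinary with the inertial characters $\psi_{v,i}$. In a basis of eigenvectors for $\Delta^0$, its ordinary flag is the standard flag, because it is stable under $G_v\cap\Delta$. So (\ref{eq_dual})--(\ref{eq_weight}) hold at all classical points, and hence in the Hecke algebra. The identities in (2) and (3) follow in the same way from local-global compatibility. The spherical idempotents are integral, since the Iwahori subgroup has index congruent to $6$ modulo $p$.

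Part (4) is the control theorem, together with base change and descent between the unitary group and $\GL_3$ \cite{Rog90,Lab11}. Note that $r$ is ordinary with weights differing by at least 2. It is therefore crystalline, which accounts for $\Pi$ being unramified above $p$.
\end{proof}

We write $\cP=\cP_\emptyset$, $M=M_\emptyset$ and $\mathfrak J_F=\Ann_{\cP}M$. The ring $\cP/\mathfrak J_F$ is finite over $\Lambda$.

\section{Galois theory}\label{sec_galois}

\subsection{Ordinary lifts}

Let $F$ be admissible or equal to $L$, and let $A$ be a complete Noetherian local ring with finite residue field of characteristic $p$. A \emph{lift} over $A$ is a continuous homomorphism $r:\Gamma\to\cG(A)$ such that:
\begin{itemize}
\item $r|_\Delta=r_0$ and $r(P)\subset1+M_3(\fm_A)$;
\item $r(G_v\cap\Gamma^0)$ is upper triangular for each $v|p$.
\end{itemize}
The second condition says that some flag lifting the standard one is stable under $G_v\cap\Gamma^0$. It is therefore independent of the choice of $G_v$, and lifts restrict to lifts over larger admissible fields.

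Let $R_F$ be the $\Z_p$-algebra representing lifts. For admissible $F$, the trace gives a map $\cP\to R_F$. Let $\Rcr$ be the quotient of $R_L$ over which the diagonal characters on each inertia group above $p$ are $\epsilon^n,1,\epsilon^{-n}$. Conjugation by $\diag(t^{-1},1,t)$ gives these rings a (completed) grading, in which the matrix entry $r_{ij}(g)$ has weight $i-j$.

\begin{lemma}\label{lem_presentation}
The rings $R_F$ and $\Rcr$ have presentations $\Z_p\llbracket X_1,\dots,X_a\rrbracket/(f_1,\dots,f_b)$ with $a$ minimal and all $X_i,f_j$ homogeneous. One can take $a-b=3d_F+1$ for $R_F$, and $a-b=1$ for $\Rcr$.
\end{lemma}

\begin{proof}
Each ring is the versal ring of a deformation problem for $r_0\bmod p$, minimally ramified away from $p$. By (\ref{eq_characters}), no constituent of $\fb\otimes\F_p$ equals $\omega$ on inertia at $v|p$. So $H^2(F_v^+,\fb\otimes\F_p)=0$, and both local conditions at $v$ are unobstructed. Their tangent spaces have dimension $h^0(F_v^+,\mathfrak{gl}_3)$ plus $6[F_v^+:\Q_p]$ and $3[F_v^+:\Q_p]$, respectively.

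Thus $a$ is the dimension of the Selmer group, and the number of relations needed is at most the dimension of the dual Selmer group; see \cite{Boc07} or \cite[\S2.2]{CHT08}. Globally $h^0(\mathfrak{gl}_3)=1$ and $h^0(\mathfrak{gl}_3(1))=0$. The Greenberg--Wiles formula gives the differences $1+6d_F-3d_F$ and $1+3d_L-3d_L$. Homogeneous generators and relations exist by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lem_image}
\begin{enumerate}
\item Let $r$ be a lift over a domain, with $r_{21}$ not identically zero on $\Gamma^0$. Then $r|_{\Gamma^0}$ is either lower triangular or absolutely irreducible over the fraction field.
\item Let $r$ be a lift over the ring of integers of a local field, with $r|_{\Gamma^0}$ absolutely irreducible. Then the Zariski closure of $r(P)$ lies between $\mathbf H$ and $\mathbb G_m\mathbf H$, where $\mathbf H$ is $\mathrm{SL}_3$ or a conjugate of $\mathrm{SO}_3$.
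\end{enumerate}
\end{lemma}

\begin{proof}
A subspace stable under $\Delta^0$ is spanned by some of the standard basis vectors $v_1,v_2,v_3$. Conjugating by $c$, we see that the orthogonal complement for $J$ of a $\Gamma^0$-stable subspace is stable. The assumption in (1) rules out $\langle v_1\rangle$ and $\langle v_1,v_3\rangle$, hence also $\langle v_1,v_2\rangle$ and $\langle v_2\rangle$. The remaining subspaces $\langle v_3\rangle$ and $\langle v_2,v_3\rangle$ are orthogonal complements. This proves (1).

For (2), suppose that $r|_P$ is reducible. It is not scalar, since $r(\Gamma^0)$ is not abelian. By Clifford theory, a generator of $\Delta^0$ then permutes three lines cyclically, so its cube is scalar. This contradicts $\omega^{3n}\neq1$.

The component group of the closure of $r(P)$ is a $p$-group, and $p>3$. By Clifford theory again, the identity component is irreducible or scalar. It is not scalar, as a finite $p$-group has no irreducible projective representation of dimension 3. Its derived group $\mathbf H$ is therefore a connected semisimple irreducible subgroup of $\GL_3$. So $\mathbf H$ is as stated, and its normalizer is $\mathbb G_m\mathbf H$.
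\end{proof}

In the situation of (2), $r$ is absolutely irreducible on every open subgroup of $\Gamma^0$. Let $\Gamma_\infty\subset P$ be the subgroup fixing $F(\zeta_{p^\infty})$. It contains the commutator subgroup of $P$. So $r|_{\Gamma_\infty}$ is absolutely irreducible too, and regular semisimple elements are dense in the closure of its image.

A \emph{ray} is a lift over $k\llbracket s\rrbracket$, for a finite field $k$, of the form
\[ g\mapsto\exp\bigl(s\,z(g)+s^2w(g)\bigr)\,r_0(g), \]
where $z:\Gamma\to\fn_1\otimes k$ is non-zero and $w:\Gamma\to\fn_2\otimes k$. We use the same word for the kernel of $R_F\to k\llbracket s\rrbracket$, a prime of dimension one. The function $z$ is a cocycle with non-zero class, and $r_{21}\neq0$. As $\fn_1\otimes k$ has no $\Delta$-invariants, inflation-restriction shows that a ray remains a ray over any larger admissible field.

\subsection{The existence of auxiliary primes}

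In this subsection $F$ is admissible. We begin with Taylor--Wiles primes. Let $r$ be a lift over the ring of integers $A$ of a local field $E$, of either characteristic, with uniformizer $\varpi$. Suppose that $r|_{\Gamma^0}$ is absolutely irreducible. Let $\fg=M_3(A)$, with the adjoint action of $\Gamma$, and let $\fg_E=\fg\otimes_AE$. Write $H^1_{\mathrm{ord}}(\Gamma_Q,\fg/\varpi^m)$ for the group of classes which, at each $v|p$, come from the cohomology of $\fb\otimes A/\varpi^m$.

\begin{lemma}\label{lem_tw}
There are $\sigma_1,\dots,\sigma_s\in\Gamma_\infty$ with each $r(\sigma_i)$ regular semisimple, a constant $C$, and for every $N\geq1$ a set $Q_N=\{v_{1,N},\dots,v_{s,N}\}$ of places of $F^+$ split in $F$, satisfying the following conditions.
\begin{enumerate}
\item $q_{v_{i,N}}\equiv1\bmod p^N$ and $r(\Frob_{\tilde v_{i,N}})\equiv r(\sigma_i)\bmod\varpi^N$.
\item For $m\leq N$, the length of $H^1_{\mathrm{ord}}(\Gamma_{Q_N},\fg/\varpi^m)$ is at most $(3d_F+3s)m+C$.
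\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ represent a non-zero class in $H^1(\Gamma,\fg_E(1))$. The $\Gamma_\infty$-invariants of $\fg_E(1)$ are $E(\delta\epsilon)$, a non-trivial character of the abelian group $\Gamma/\Gamma_\infty$. So the class remains non-zero on $\Gamma_\infty$, where it defines a non-trivial deformation $(1+\xi\phi)r$ over $E[\xi]/(\xi^2)$. A deformation of an absolutely irreducible representation is determined by its trace. Hence $\tr(\phi(\sigma)r(\sigma))$ is not identically zero on $\Gamma_\infty$.

The Zariski closure of the image of this deformation maps onto that of $r(\Gamma_\infty)$ by an open map. Its elements with regular semisimple image are therefore dense. So there is $\sigma\in\Gamma_\infty$ with $r(\sigma)$ regular semisimple and $\tr(\phi(\sigma)r(\sigma))\neq0$. The latter implies $\phi(\sigma)\notin(\sigma-1)\fg_E$.

By induction we find $\sigma_1,\dots,\sigma_s$ such that $H^1(\Gamma,\fg_E(1))\to\bigoplus_i\fg_E/(\sigma_i-1)$ is injective. The cohomology groups of $\fg(1)$ with restricted ramification are finitely generated over $A$. It follows that the kernel of
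\begin{equation}\label{eq_dual_selmer}
H^1(\Gamma,\fg(1)/\varpi^m)\to\bigoplus_i\fg/(\varpi^m,\sigma_i-1)
\end{equation}
has length bounded independently of $m$.

Take a finite quotient of $\Gamma$ through which $\epsilon\bmod p^N$, $r\bmod\varpi^N$ and all cocycles with values in $\fg(1)/\varpi^m$, $m\leq N$, factor. Choose distinct places $v_{i,N}$ with Frobenius equal to $\sigma_i$ in this quotient. The dual Selmer group is then contained in the kernel of (\ref{eq_dual_selmer}). In the Greenberg--Wiles formula, the places above $p$ contribute at most $6d_Fm$, the infinite places contribute $-3d_Fm$, and each $v_{i,N}$ contributes $3m+O(1)$. The term $H^0(\Gamma,\fg/\varpi^m)$ is bounded because $\fg_E^\Gamma=0$. This proves (2).
\end{proof}

The second kind of auxiliary prime allows us to join two rays.

\begin{lemma}\label{lem_join}
Given two rays for $F$, there is an admissible $F'\supset F$ such that their restrictions lie on a common irreducible component of $\Spec R_{F'}$.
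\end{lemma}

\begin{proof}
Let the rays be given by $(z,w)$ and $(z',w')$, over the same field $k$. It is enough to find a lift over $k\llbracket s,s'\rrbracket$ of the form
\[ \exp\bigl(sz+s'z'+s^2w+ss'u+s'^2w'\bigr)\,r_0, \]
with $u$ valued in $V=\fn_2\otimes k$. This is a homomorphism if and only if
\[ u(gh)-u(g)-gu(h)=\tfrac12\bigl([z(g),gz'(h)]+[z'(g),gz(h)]\bigr). \]
The right side is a 2-cocycle which is unramified outside $p$ and vanishes on each $G_v$.

By the Chebotarev density theorem, there is a finite set $\Sigma$ of places of $F^+$, lying over primes $l\equiv1\bmod p$ unramified in $F$, such that no non-zero class in $H^1(\Gamma,V^\vee(1))$ is trivial at all of $\Sigma$. By Poitou--Tate duality, once ramification at $\Sigma$ is allowed, locally trivial classes in $H^2(V)$ vanish and $H^1(V)\to\bigoplus_{v|p}H^1(F_v^+,V)$ is surjective. So there is a solution $u$, unramified outside $p$ and $\Sigma$, which is a coboundary on each $G_v$.

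After adding a coboundary, we have $u|_\Delta=0$. Then $u|_{G_v}=0$, since $G_v\cap\Delta$ has no invariants in $V$. Let $F'$ be the compositum of $F$ with the subfields of degree $p$ of the fields $\Q(\zeta_l)$. By Abhyankar's lemma, $u$ is unramified outside $p$ over $F'$.
\end{proof}

The third kind controls the reducible locus. For a character $\eta:\Delta\to\F_p^\times$, let $\Sel_F(\eta)\subset H^1(\Gamma_F,\eta)$ be the subspace of classes which are trivial at all places above $p$. Set
\[ \mathcal E=\{\omega,\ \omega\delta,\ \omega^{-n},\ \omega^{-n}\delta,\ \omega^{-2n}\delta\},\qquad s(F)=\sum_{\eta\in\mathcal E}\dim\Sel_F(\eta). \]

\begin{proposition}\label{prop_tower}
There is an admissible $F'\supset F$ with $[F':F]=p$ and $s(F')\leq s(F)+5p$.
\end{proposition}

\begin{proof}
For $\eta\in\mathcal E$, put $A_\eta=\Sel_F(\eta)$ and $B_\eta=H^1(\Gamma,\eta^{-1}\omega)$. The Greenberg--Wiles formula gives $\dim A_\eta\leq\dim B_\eta$. We represent classes by the cocycles which vanish on $\Delta$. The ten characters $\eta$, $\eta^{-1}\omega$ are distinct, so these ten spaces lie in distinct eigenspaces of $\Hom(P,\F_p)$. We can therefore choose an alternating form $\langle\ ,\ \rangle$ on $\Hom(P,\F_p)$ whose restriction to each $A_\eta\times B_\eta$ has trivial left kernel. Write it as
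\[ \langle a,b\rangle=\sum_i\bigl(a(g_i)b(h_i)-a(h_i)b(g_i)\bigr),\qquad g_i,h_i\in G_{F(\zeta_p)}, \]
and set $\sigma=\prod_i[g_i,h_i]$.

Let $a\in A_\eta$ and $b\in B_\eta$. The class of $a\cup b$ in $H^2(F^+,\mu_p)$ is locally trivial everywhere, hence zero. Choose cochains $e_{a,b}$ on $G_{F^+}$, bilinear in $(a,b)$, with $de_{a,b}=-a\cup b$. On $G_{F(\zeta_p)}$, the triple $(a,b,e_{a,b})$ is a homomorphism to the Heisenberg group. Thus
\[ a(\sigma)=b(\sigma)=0,\qquad e_{a,b}(\sigma)=\langle a,b\rangle. \]

Let $\Sigma$ be a finite set of places, containing those above $p$, outside which all $e_{a,b}$ are unramified. Choose $v\notin\Sigma$ whose Frobenius agrees with $\sigma$ in a sufficiently large finite quotient of $G_{F^+}$. As $\sigma$ is a product of commutators in $G_{F(\zeta_p)}$, every class in $H^1(F^+,\mu_p)$ unramified outside $\Sigma$ is trivial at $v$. By Poitou--Tate duality (this is the criterion of Gras and Munnier), there is a character $\psi:G_{F^+}\to\F_p$ which is ramified exactly at $v$ and trivial at all places of $\Sigma$. Let $F'^+$ be the field that it cuts out, let $F'=FF'^+$, and let $\gamma$ generate $\Gal(F'/F)$.

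Fix $\eta$, and put $A'=\Sel_{F'}(\eta)$. Since $\eta$ is non-trivial, restriction identifies $A'^{\gamma=1}$ with a space of classes over $F^+$ which are trivial above $p$ and unramified at the other places except $v$. This space contains $A_\eta$ with codimension at most 1. We claim that
\begin{equation}\label{eq_claim}
A_\eta\cap(\gamma-1)A'=0.
\end{equation}
Granting this, $\gamma$ has at most $\dim A_\eta+1$ Jordan blocks on $A'$, and at most one of them has size greater than 1. So $\dim A'\leq\dim A_\eta+p$, which proves the proposition.

Suppose that $a=(\gamma-1)a'$ with $a\in A_\eta$ and $a'\in A'$. By Shapiro's lemma, $a'$ is a class over $F^+$ with coefficients in $\eta\otimes\F_p[\Gal(F'/F)]$. It is killed by $(\gamma-1)^2$, and no subquotient of these coefficients has invariants. So it comes from the 2-dimensional submodule, whose extension class is a non-zero multiple of $\psi$. After scaling, we obtain a cochain $u$ with $du=-\psi\cup a$. It is unramified outside $p$ and $v$. At the places of $\Sigma$ it restricts to a cocycle, which is a coboundary above $p$.

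For $b\in B_\eta$, the cochain $\psi\cup e_{a,b}+u\cup b$ is a 2-cocycle with values in $\mu_p$, so its local invariants sum to zero. Outside $\Sigma\cup\{v\}$ it is unramified. At a place of $\Sigma$ it equals $u\cup b$, where either $u$ is a coboundary or both factors are unramified. These invariants all vanish, and therefore so does the invariant at $v$.

At $v$ we have $a=b=0$. The cocycle there is the product of the ramified character $\psi$ with the unramified character taking Frobenius to $\langle a,b\rangle$. Hence $\langle a,b\rangle=0$ for all $b$, and so $a=0$. This proves (\ref{eq_claim}).
\end{proof}

We call an admissible field $F$ \emph{large} if $d_F>2s(F)+1$. By repeated use of Proposition \ref{prop_tower}, every admissible field is contained in a large one.

\section{$R=\mathbb T$}\label{sec_rt}

Let $F$ be admissible, and write $d=d_F$. We call a prime of $R_F$ \emph{pro-automorphic} if it contains the image of $\mathfrak J_F$. We call an irreducible component pro-automorphic if its generic point is.

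\subsection{Patching at an irreducible point}

\begin{theorem}\label{thm_patching}
Let $A$ be the ring of integers of a local field $E$, and let $y:R_F\to A$ correspond to a lift $r$ with $r|_{\Gamma^0}$ absolutely irreducible. If $\ker y$ is pro-automorphic, then so is every prime contained in $\ker y$.
\end{theorem}

\begin{proof}
Take the data of Lemma \ref{lem_tw}, and fix a non-principal ultrafilter on the positive integers. Below, `most $N$' and the symbol $\prod^{\ast}_N$ refer to this ultrafilter and its ultraproduct. Abbreviate $\cP_N=\cP_{Q_N}$ and $M_N=M_{Q_N}$. Let $\tau_{i,N}\in P_{Q_N}$ generate an inertia group at $\tilde v_{i,N}$.

\medskip\noindent\emph{Step 1: the patched ring.}
The group $P_{Q_N}$ is generated by lifts of fixed generators of $P$ together with the $\Delta$-conjugates of the $\tau_{i,N}$. So there is a group $\Phi$, the semidirect product of a free pro-$p$ group of finite rank with $\Delta$, with surjections $\Phi\to\Gamma_{Q_N}$ whose composites to $\Gamma$ do not depend on $N$. All the $\cP_N$ are quotients of the Noetherian pseudodeformation ring of $\Phi^0$. The same is therefore true of
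\[ \cP_\infty=\varprojlim_m\textstyle\prod^\ast_N\cP_N/\fm^m. \]
This ring surjects onto $\cP$, and so maps to $A$.

We claim that the $A$-module of continuous derivations $\partial:\cP_\infty\to A$ has rank $\rho\leq3d+3s$. By \cite{Rou96}, $T+\xi\partial T$ is the trace of a representation $\tilde r=(1+\xi\phi)r$ of $\Phi^0$ over $E[\xi]/(\xi^2)$. By (\ref{eq_dual}), the class of $\phi$ is invariant under $\Phi/\Phi^0$. We can thus take $\phi$ to be a cocycle on $\Phi$ vanishing on $\Delta$. The map $\partial\mapsto[\phi]\in H^1(\Phi,\fg_E)$ is injective, because the values of $T$ generate $\cP_\infty$.

Choose $h_1,\dots,h_9\in\Phi^0$ such that the $r(h_k)$ form a basis of $M_3(E)$. For $u\in\Z_p[\Phi^0]$, the matrix $\tilde r(u)$ is a fixed linear function of the nine traces $\tr\tilde r(uh_k)$. In particular $\phi$ is continuous, and after scaling $\partial$ it takes values in $\fg$.

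For any fixed $m'$, the derivation $\partial\bmod\varpi^{m'}$ factors through $\cP_N$ for most $N$. Apply the preceding remark to $u=g-1$ with $g\in\ker(\Phi\to\Gamma_{Q_N})$. Apply it also, using (\ref{eq_ord}), to $u=e_ige_j$ with $i>j$ and $g$ mapping into $G_v$. We find that, for fixed $m$ and most $N$, the cocycle $\phi\bmod\varpi^m$ defines a class in $H^1_{\mathrm{ord}}(\Gamma_{Q_N},\fg/\varpi^m)$.

Now $H^1(\Phi,\fg)$ is finitely generated, and $H^1(\Phi,\fg)/\varpi^m$ injects into $H^1(\Phi,\fg/\varpi^m)$. So $\rho$ independent derivations give a submodule of length at least $\rho m-O(1)$. The claim follows from Lemma \ref{lem_tw}(2).

Let $k$ be the residue field of $A$, and map $W(k)\llbracket t\rrbracket$ onto $A$ by $t\mapsto\varpi$. We denote $-\widehat\otimes_{\Z_p}W(k)\llbracket t\rrbracket$ by a dash. Let $\fp=\ker(\cP_\infty'\to A)$, and let $B$ be the completed local ring of $\cP'_\infty$ at $\fp$. As $\ker(W(k)\llbracket t\rrbracket\to A)$ is principal, the claim shows that
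\begin{equation}\label{eq_embedding}
B\text{ has embedding dimension at most }1+3d+3s.
\end{equation}

\noindent\emph{Step 2: the patched module.}
Let $S=\Lambda'\llbracket Y_{ij}:1\leq i\leq s,\ 1\leq j\leq3\rrbracket$ and $\fa=(Y_{ij})$. Let $1+Y_{ij}$ act on $M_N'$ as $\langle\tau_{i,N}\rangle_j$. For $N\geq m$, the module $M_N'/\fm_S^m$ is free over $S/\fm_S^m$. Set
\[ M_\infty=\varprojlim_m\textstyle\prod^\ast_NM_N'/\fm_S^m. \]
By \cite[Tag 0912]{Stacks}, $M_\infty$ is flat over $S$, and its formation commutes with quotients by ideals of $S$. It need not be finitely generated. The ring $\mathbf P=\prod_N\cP'_N$ acts on it.

The map $\mathbf P\to\cP_\infty'$ is surjective. Its kernel $\mathbf K$ consists of the sequences tending to zero along the ultrafilter. We have $\mathbf K=\mathbf K^2$: the maximal ideals of the $\cP'_N$ have boundedly many generators, and an element of a high power of the maximal ideal is a combination of high even powers of these generators.

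We claim that there is $\Theta\in\mathbf P$, with non-zero image in $A$, whose action on $M_\infty/\fa$ factors $\mathbf P$-linearly as
\begin{equation}\label{eq_factor}
M_\infty/\fa\to(M')^{\oplus b}\to M_\infty/\fa
\end{equation}
for some $b$. The argument is that of \cite[\S3]{NT23}. Modulo $p^N$, the Iwahori--Hecke algebra at a place of $Q_N$ is the group algebra of $\Z^3\rtimes S_3$, and the spherical idempotent is the average $e$ over $S_3$. Let $\vartheta=\prod_{i<j}(\theta_i-\theta_j)^2$. The ring $\Z_p[\Z^3][1/\vartheta]$ is Galois over its $S_3$-invariants, so $e$ generates the unit ideal of $\Z_p[\Z^3\rtimes S_3][1/\vartheta]$. There is thus an identity $\vartheta^l=\sum_k\alpha_ke\beta_k$, independent of $N$.

Let $\Theta_N\in\cP_N$ be the product over $i$ of the $l$th power of the discriminant of the characteristic polynomial of a Frobenius lift at $\tilde v_{i,N}$. By Proposition \ref{prop_hida}(3), $\Theta=(\Theta_N)$ admits a factorization (\ref{eq_factor}). Its image in $A$ is non-zero because the $r(\sigma_i)$ are regular semisimple. The same proposition shows that $M'$ is a direct summand of $M_\infty/\fa$.

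Since $\mathbf K$ kills $M'$, the ideal $\Theta\mathbf K$ kills $M_\infty/\fa$. Hence $\Theta^m\mathbf K=(\Theta\mathbf K)^m$ kills $M_\infty/\fa^m$.

\medskip\noindent\emph{Step 3: localization.}
Let $\fq$ be the kernel of the map $S\to S/\fa=\Lambda'\to A$. Let $\widehat S$ be the completion of $S_\fq$, a regular local ring of dimension $1+3d+3s$. Let $V_m$ be the localization of $M_\infty/\fq^m$ at the preimage of $\fp$ in $\mathbf P$.

This localization inverts $\Theta$ and $t$. So $V_m$ is a module over $(\cP'_\infty)_\fp$, and it is flat over the Artinian ring $(S/\fq^m)[1/t]=\widehat S/\fq^m$. We have $V_{m+1}/\fq^m=V_m$. By (\ref{eq_factor}), $V_1$ has finite dimension over $E$, so $\fp$ acts nilpotently on it. It contains $(M'/\fq)_\fp$, which is non-zero because $\ker y$ is pro-automorphic. Therefore $V=\varprojlim V_m$ is a non-zero finite free $\widehat S$-module, with a commuting action of $B$.

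The characteristic polynomial of $\tau_{i,N}$ maps to $(X-1)^3$ in $\cP[X]$. By Proposition \ref{prop_hida}(2),
\begin{equation}\label{eq_diamond}
Y_{ij}^3V\subset\ker(\cP'_\infty\to\cP')\,V\subset\fp V.
\end{equation}
Also $\fq\cap\Lambda'$ maps into $\fp$. So each of $\fp V$ and $\fq V$ contains a power of the other ideal times $V$. Comparing Hilbert functions, we see that $V$ is a finite $B$-module of dimension $1+3d+3s$. By (\ref{eq_embedding}), $B$ is regular and $V$ has full support.

Let $\fr$ be a prime of $\cP$ contained in $\ker(\cP\to A)$. The completed local ring of $\cP'$ at $\fp$ is flat over $\cP$, so has a prime $\widehat\fr$ above $\fr$. This ring is a quotient of $B$, so the fibre of $V$ at $\widehat\fr$ is non-zero. By (\ref{eq_diamond}), $\fa$ acts nilpotently on this fibre. Hence the fibre of $V/\fa V$ at $\widehat\fr$ is also non-zero. But by (\ref{eq_factor}), any lift to $\mathbf P$ of an element of $\mathfrak J_F$ kills $V/\fa V$. Thus $\mathfrak J_F\subset\fr$.
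\end{proof}

\subsection{Connectedness}

\begin{proposition}\label{prop_connected}
Suppose that $F$ is large, and let $\fq\subset R_F$ be a ray. If one irreducible component of $\Spec R_F$ through $\fq$ is pro-automorphic, then all of them are.
\end{proposition}

\begin{proof}
Let $Z\subset\Spec R_F/p$ be the locus where $r|_{\Gamma^0}$ is lower triangular. By (\ref{eq_characters}), its tangent space is
\[ H^1(\Gamma,\F_p)\oplus H^1(\Gamma,\delta)^2\oplus\Sel_F(\omega^{-n})\oplus\Sel_F(\omega^{-n}\delta)\oplus\Sel_F(\omega^{-2n}\delta). \]
The Greenberg--Wiles formula gives $h^1(\Gamma,\F_p)=1+\dim\Sel_F(\omega)$ and $h^1(\Gamma,\delta)=d+\dim\Sel_F(\omega\delta)$. So $\dim Z\leq2d+1+2s(F)<3d$.

By Lemma \ref{lem_presentation}, $(R_F)_\fq$ is a quotient of a regular local ring of dimension $a$ by $a-3d-1$ elements. Grothendieck's connectedness theorem \cite[\S\S19.2--19.3]{BS13} says that its spectrum cannot be disconnected by removing a closed subset of dimension less than $3d$.

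Suppose that the proposition fails. Then some pro-automorphic component $C$ meets a component $C'$ which is not pro-automorphic, in dimension at least $3d$ locally at $\fq$. Intersecting with $p=0$ and using $\dim R_F/\fq=1$, we find a prime $\fr\subset\fq$ of $C\cap C'$ with $p\in\fr$ and $\dim R_F/\fr\geq3d$.

Then $\fr\notin Z$, so some entry above the diagonal is non-zero modulo $\fr$. So is some entry $r_{21}(g)$, since $\fr\subset\fq$. Choose a prime of dimension one containing $\fr$ but not the product of these two entries, and normalize the quotient. By Lemma \ref{lem_image}(1), the resulting lift satisfies the hypotheses of Theorem \ref{thm_patching}. So $C'$ is pro-automorphic, a contradiction.
\end{proof}

\section{Deduction of the main theorem}\label{sec_main}

We first construct one pro-automorphic component through a ray, and use it to reach every other ray. We then apply Theorem \ref{thm_algebra} to $\Rcr$. The numerical bound follows by counting cusp forms.

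\subsection{Some preliminary results}

\begin{lemma}\label{lem_seed}
There is an admissible field $F_1$, and a ray for $F_1$ whose restriction to any admissible $F\supset F_1$ lies on a pro-automorphic component of $\Spec R_F$.
\end{lemma}

\begin{proof}
Choose a prime $q\equiv1\bmod3p$ unramified in $F_0$, and a Dirichlet character $\psi$ of conductor $q$ and order $p$. Let $F_1$ be the compositum of $F_0$ with the field cut out by $\psi$. Let $\delta_3$ be the quadratic character of conductor 3; it agrees with $\delta$ on $G_{F_0^+}$. Put $\lambda=\delta_3^{n+1}\psi$, a primitive character of conductor $N\in\{q,3q\}$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$.

Consider the Eisenstein series of weight $n+1$ and character $\lambda$ with Fourier coefficients $\sum_{a|m}\lambda(a)a^n$. Its constant terms at all cusps lie in $L(-n,\lambda)\cO$. Since $p>n+2$, the formula for generalized Bernoulli numbers gives
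\[ L(-n,\lambda)\equiv(1-q^n)L(-n,\delta_3^{n+1})\equiv0\bmod\varpi. \]
So the Eisenstein series is a cusp form modulo $\varpi$.

We lift it as in \cite{Cay89}. The Sylow $p$-subgroup $C$ of $(\Z/N)^\times$ acts freely on $X_1(N)$, and the sheaf of cusp forms of weight $n+1\geq3$ has no $H^1$. So $S_{n+1}(\Gamma_1(N),\cO)$ is projective over $\cO[C]$ and surjects onto the cusp forms modulo $\varpi$. Its Eisenstein summand is therefore non-zero and free over $\cO[C]$, and contains a newform $f$ of character $\lambda$. This form has $a_p(f)\equiv1\bmod\varpi$.

Let $\rho$ be the representation attached to $f$ with determinant $\lambda\epsilon^n$. Its residual constituents are $\omega^n\delta_3^{n+1}$ and $1$. At $p$ it has a stable line on which inertia acts by $\epsilon^n$. At the primes dividing $N$, inertia acts by $\lambda\oplus1$, so $\rho|_{G_{F_1}}$ is unramified outside $p$. The form $f$ is not of CM type, since $\omega^{2n}\neq1$. Hence $\ad^0\rho$ is irreducible on every open subgroup.

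Write $\rho|_{G_{F_1^+}}=\left(\begin{smallmatrix}a&b\\c'&d'\end{smallmatrix}\right)$ in a basis in which $\Delta$ acts by $\diag(\chi,1)$. Scale the basis as in \cite{Rib76}, so that the values of $c'$ generate $\cO$. Then $b$ takes values in $\varpi\cO$. Over the domain $\cO\llbracket s,s'\rrbracket/(ss'-\varpi)$ we have the representation
\[ \begin{pmatrix}a&s'b/\varpi\\sc'&d'\end{pmatrix}. \]
Compose it with $\GL_2\to\mathrm{PGL}_2\cong\mathrm{SO}(J)$, and multiply by $\jmath^{(1-\delta)/2}$. The result is a lift. Setting $s'=0$ gives a ray.

Setting $s=s'=\sqrt\varpi$ gives a lift isomorphic on $G_F$ to $\ad^0\rho$. This is $r(\Pi)$, where $\Pi\in\cA_n(F)$ is the base change of the adjoint lift of $f$. (The base change of $f$ to the totally real field $F^+$ exists by \cite{Die15}; one then takes the adjoint lift and its quadratic base change to $F$.) So this point is pro-automorphic, by Proposition \ref{prop_hida}(4). By Theorem \ref{thm_patching}, any component of $\Spec R_F$ containing the whole family is pro-automorphic.
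\end{proof}

\begin{theorem}\label{thm_proautomorphic}
Let $\fr$ be a prime of $R_L$ which is contained in a ray. Then there is an admissible field $F$ such that the pullback of $\fr$ to $R_F$ is pro-automorphic.
\end{theorem}

\begin{proof}
Let $\fq$ be the given ray and $\fq'$ the ray of Lemma \ref{lem_seed}. By Lemma \ref{lem_join} and Proposition \ref{prop_tower}, there is a large admissible $F\supset F_1$ such that their restrictions lie on a common component of $\Spec R_F$. Proposition \ref{prop_connected}, applied at $\fq'$, shows that this component is pro-automorphic. Applied at $\fq$, it then shows that all components through $\fq$ are pro-automorphic. The pullback of $\fr$ lies on one of them.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm_main}
Let $L$ be a CM field, $w$ a finite place of $L$, and $n\geq2$. Let $p>4n+2$ be a prime which divides neither $q_wD_Lh_L$ nor the numerator of $L(-2n,\delta)$. Then the $p$-part of $\#K_{2n}(\cO_L)$ divides $N_{n,w}$.
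\end{theorem}

\begin{proof}
Let $H=K_{2n}(\cO_L)\otimes\Z_p$; we may assume that $H\neq0$. By the theorem of Rost and Voevodsky, $H\cong H^2(\cO_L[1/p],\Z_p(n+1))$ \cite[Theorem VI.8.2]{Wei13}. The corresponding local groups above $p$ vanish. Poitou--Tate duality therefore identifies $\Hom(H,A)$, for a finite $\Z_p$-module $A$, with the group of classes in $H^1(\cO_L[1/p],A(-n))$ which are trivial above $p$. We check the hypotheses of Theorem \ref{thm_algebra} for $\Rcr$.

\medskip\noindent\emph{The lower triangular locus.}
Consider a lower triangular lift classified by $\Rcr$, over an Artinian ring $A$. Since $p\nmid h_L$, its diagonal characters on $G_L$ are $\epsilon^n,1,\epsilon^{-n}$. Its unipotent part is $\exp(z+u)$, where $z$ and $u$ take values in $\fn_1\otimes\fm_A$ and $\fn_2\otimes\fm_A$ and vanish on $\Delta$ and on each $G_v$. Here $\fn_1$ is induced from the character $\epsilon^{-n}$ of $G_L$. By Shapiro's lemma, the possible cocycles $z$ form $\Hom(H,\fm_A)$.

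For each $z$ there is a unique $u$. Indeed, the main conjecture \cite{Wil90} shows that the minus part of $H^2(\cO_L[1/p],\Z_p(2n+1))$ has order $L(-2n,\delta)$ up to a $p$-adic unit. So it vanishes, and by duality the map
\[ H^1(\Gamma_L,\omega^{-2n}\delta)\to\bigoplus_{v|p}H^1(L_v^+,\omega^{-2n}\delta) \]
is injective. Its target has dimension $d_L$. The character is totally odd, so the global Euler characteristic formula gives $h^1=d_L+h^2$. Hence the map is bijective and $h^2=0$. By d\'evissage the same holds with coefficients in $\fn_2\otimes\fm_A$, which gives the existence and uniqueness of $u$.

Thus the quotient of $\Rcr$ by its elements of negative weight is the completed symmetric algebra of $H$, with $H$ in weight 1. In the presentation of Lemma \ref{lem_presentation}, the variables are therefore $z_1,\dots,z_h$ of weight 1, where $h=\dim H/p$, and $x_1,\dots,x_k$ of negative weight. There are $h+k-1$ relations. Modulo $(x)$, those of weight 1 give a minimal presentation of $H$ and generate all the others. After subtracting suitable multiples of them, the others lie in $(x)$. So hypotheses (1) and (2) hold, with $X=\Proj\bigoplus_{m\geq0}\Rcr_m$.

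\medskip\noindent\emph{Points of characteristic $p$.}
Every point $y\in X$ specializes to a closed point, and a closed point determines a ray. The ring $\Rcr$ is a completion of $\bigoplus_{m\in\Z}\Rcr_m$, hence flat over it. By going down, the homogeneous prime of $y$ lies under a prime $\fr$ of $\Rcr$ contained in a ray. Let $r$ be the lift over $\Rcr/\fr$. It has $r_{21}\neq0$.

By Theorem \ref{thm_proautomorphic}, there is an admissible $F$ such that $\tr r|_{G_F}$ is a point of $\cP/\mathfrak J_F$. This ring is finite over $\Lambda$, and $\Lambda$ acts through the fixed weight $\Lambda\to\Z_p$. So the traces on $G_F$ generate a finite $\Z_p$-algebra.

If $y$ has characteristic $p$, this algebra is $\F_p$, and the traces on $G_F$ are the residual ones. Then $r$ is unipotent on an open subgroup of $P$, and so on all of $P$. The $P$-invariants form a non-zero proper $\Gamma^0$-stable subspace. By Lemma \ref{lem_image}(1), $r$ is lower triangular. This is hypothesis (3).

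\medskip\noindent\emph{Points of characteristic $0$.}
Theorem \ref{thm_algebra} now shows that $X[1/p]$ is finite. A point $y\in X(\barqp)$ is represented, after conjugation by a suitable $\diag(t^{-1},1,t)$, by a lift $r_y$ over the ring of integers of a finite extension of $\Q_p$. It is not lower triangular, as $H$ is finite. So it is irreducible on $G_L$, and on every open subgroup, by Lemma \ref{lem_image}.

Proposition \ref{prop_hida}(4) shows that $r_y|_{G_F}$ is automorphic. Soluble descent \cite[Lemma 1.4]{BGHT}, applied to each cyclic step of $F/L$, shows that $r_y|_{G_L}$ is automorphic. It is crystalline above $p$ and unramified elsewhere, so it equals $r(\Pi_y)$ for some $\Pi_y\in\cA_n(L)$.

The map $y\mapsto\Pi_y$ is injective. An isomorphism between two such lifts on $G_L$ commutes with $\Delta^0$, so is diagonal. By Schur's lemma it commutes with $r_0(c)$ up to a scalar. It is therefore a scalar multiple of some $\diag(t^{-1},1,t)$.

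The scheme $X[1/p]$ is reduced. A tangent vector at $y$ gives an ordinary first-order deformation with fixed weights, which is crystalline because $n\geq2$. It thus defines a class in $H^1_f(L^+,\ad r_y)$. By \cite[Theorem A]{NT23}, this group vanishes if $r_y(\Gamma_\infty)$ is enormous. That holds here, since by Lemma \ref{lem_image} the regular semisimple elements of $r_y(\Gamma_\infty)$ span the matrix algebra. So the deformation is conjugation by a $\Delta$-invariant element of $\mathfrak{gl}_3$. Such an element is a multiple of $\diag(-1,0,1)$, and the tangent vector to $X$ is zero.

\medskip
Finally, take $\ell=q_w^n(q_w^n+1+q_w^{-n}-\tr r(\Frob_w))\in\Rcr$, where $r$ is now the universal lift. It has weight 0 and vanishes on the lower triangular locus. By Theorem \ref{thm_algebra}, $\#H$ divides
\[ \prod_{y\in X(\barqp)}\iota^{-1}\Bigl(q_w^n\bigl(q_w^n+1+q_w^{-n}-a_w(\Pi_y)\bigr)\Bigr). \]
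The remaining factors of $N_{n,w}$ are algebraic integers, so $\#H$ divides $N_{n,w}$.
\end{proof}

\subsection{Application to torsion primes}\label{sec_application}

\begin{theorem}\label{thm_bound}
Let $F$ be a totally real or CM field, let $d$ be the degree of its maximal totally real subfield, and let $n\geq2$. Every prime $p$ dividing $\#K_{2n}(\cO_F)$ satisfies $\log p\leq c(d)D_F^8n^{3d+1}$.
\end{theorem}

\begin{proof}
Implied constants depend only on $d$. If $F$ is CM, put $L=F$. Otherwise put $L=F(\sqrt{-1})$; then $D_L\leq4^dD_F^2$, and the odd part of $K_{2n}(\cO_F)$ injects into $K_{2n}(\cO_L)$. It therefore suffices to prove that $\log p\ll D_L^4n^{3d+1}$ for each $p$ dividing $\#K_{2n}(\cO_L)$.

We first count $\cA_n(L)$. Let $G$ be the totally definite unitary group in three variables for $L/L^+$. By \cite[\S\S13.3, 14.6]{Rog90}, each $\Pi\in\cA_n(L)$ is the base change of a stable packet on $G$, all of whose members are automorphic. The component at infinity has highest weight $(n-1,0,1-n)$ at each place, and so has dimension $n^{3d}$.

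At a finite place $v$ unramified in $L$, the local packet has a spherical member. If $v$ ramifies, the Satake parameter of $\Pi$ above $v$ has the form $\{\alpha,\pm1,\alpha^{-1}\}$. The packet then has a member which is spherical, for a special maximal compact subgroup, after a twist by one of two characters of the determinant. Let $U$ be the product of these maximal compact subgroups. We have shown that each $\Pi$ occurs at a fixed level of index at most $2^t$ in $U$, where $t$ is the number of ramified finite places.

The mass of $U$ is $\ll|L(0,\delta)\zeta_{L^+}(-1)L(-2,\delta)|$ \cite{GHY01}. By the functional equations, this is $\ll D_L^{7/2}$. We have $2^t\ll D_L^{1/2}$, and finite subgroups of $\GL_3(L)$ have order $\ll1$. Hence
\[ \#\cA_n(L)\ll D_L^4n^{3d}. \]

Take $w$ above $2$. By (\ref{eq_size}), $\log|N_{n,w}|\ll D_L^4n^{3d+1}$. This bounds the primes to which Theorem \ref{thm_main} applies, and indeed the whole part of $\#K_{2n}(\cO_L)$ supported at those primes.

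Any other prime is at most $4n+2$, or divides $D_Lh_L$, or divides the numerator of the non-zero rational number $L(-2n,\delta)$. We have $\log h_L\ll\log D_L$. The denominator of $L(-2n,\delta)$ divides $\#H^0(L,\Q/\Z(2n+1))$ \cite{DR80}, whose logarithm is $\ll n\log n$. By the functional equation, the logarithm of the numerator is then $\ll n\log(nD_L)$. So these primes satisfy the bound as well.
\end{proof}

\end{document}
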